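\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mk}{\mathfrak}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Minimal embeddings of principal $S^1$-bundles]{Minimal embeddings of principal $S^1$-bundles in $\mathbb S^4$: classification and non-uniqueness}
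\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a principal $S^1$-bundle over a closed orientable surface embeds minimally in the unit $4$-sphere if and only if its Euler number is $0$ or $\pm1$, and that each such bundle has infinitely many pairwise non-congruent minimal embeddings. In particular, the Heisenberg nilmanifold and the products $S^1\times\Sigma_{\mk g}$ of every genus are minimal hypersurfaces of $\mb S^4$. The case of the $3$-torus disproves a uniqueness conjecture of Carlotto and Schulz. The examples are obtained by resolving the two conical singularities of a minimal hypersurface of Lawson type.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the round sphere is to decide which closed manifolds occur as its embedded minimal hypersurfaces, and in how many ways. In $\mb S^3$, Lawson \cite{Law} showed that every closed surface which embeds at all also embeds minimally, and Choi--Schoen \cite{ChS} showed that the embedded minimal surfaces of a given genus form a compact set. Much less is known in $\mb S^4$, where Hsiang raised the following problem in 1993 (see \cite[Question 1.1]{W}).

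\begin{question}[Hsiang]
Which closed $3$-manifolds, other than $S^3$, $S^1\times S^2$, $T^3$ and $SO(3)/\mb Z_2^2$, can be embedded minimally in $\mb S^4$?
\end{question}

Let $\Sigma_{\mk g}$ be the closed orientable surface of genus $\mk g$, and let $Y_{\mk g,\mk e}$ be the principal $S^1$-bundle over $\Sigma_{\mk g}$ with Euler number $\mk e$. The manifolds $Y_{\mk g,\mk e}$ and $Y_{\mk g,-\mk e}$ are diffeomorphic. Recently, T.~Wang \cite{W} used equivariant min-max theory to obtain infinitely many irreducible answers to Hsiang's question. He constructed a minimal embedding of $Y_{\mk g,0}=S^1\times\Sigma_{\mk g}$ for \emph{odd} $\mk g$, and of $Y_{\mk g,1}$ for \emph{sufficiently large} $\mk g$ \cite[Theorem 1.2, Corollary 1.7]{W}. In the remaining cases his argument does not exclude a loss of genus in the min-max limit.

\subsection{Main results}
We settle the realization problem for all the bundles $Y_{\mk g,\mk e}$, and we show that a minimal embedding is never unique.

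\begin{theorem}\label{main}
Let $\mk g\ge0$ and $\mk e\in\mb Z$. Then $Y_{\mk g,\mk e}$ admits a minimal embedding into $\mb S^4$ if and only if $|\mk e|\le1$. Moreover, for every $\mk g\geq 0$ and $\mk e\in\{0,1\}$ there is a sequence of closed embedded minimal hypersurfaces $\Gamma_k\subset\mb S^4$ such that
\begin{itemize}
\item[(i)] the suspended Hopf action is free on $\Gamma_k$, and $\Gamma_k\to\Gamma_k/S^1$ is the bundle $Y_{\mk g,\pm\mk e}$;
\item[(ii)] the $\Gamma_k$ are pairwise non-congruent, and their Morse indices tend to infinity;
\item[(iii)] $\mc H^3(\Gamma_k)<2\pi^2+\pi^3$;
\item[(iv)] $\Gamma_k$ converges, as varifolds and in Hausdorff distance, to a minimal hypersurface that depends only on $\mk g$ and has exactly two singular points. The tangent cone at each of them is the cone over the Clifford torus.
\end{itemize}
\end{theorem}

The necessity of $|\mk e|\le1$ is a classical topological obstruction \cite{Han}; see \cite{CH} for much more on such obstructions. For $\mk g=0$, infinitely many embeddings were found by Hsiang \cite{Hs83,Hs87}. The new content of the theorem is the case $\mk g\ge1$. It includes the following topological types, which are not covered by \cite{W}.

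\begin{corollary}
The product $S^1\times\Sigma_{\mk g}$ embeds minimally in $\mb S^4$ for every even $\mk g\geq 2$. So does $Y_{\mk g,1}$ for every $\mk g\geq1$, and in particular the Heisenberg nilmanifold $Y_{1,1}$.
\end{corollary}

Carlotto and Schulz constructed a minimally embedded $T^3\subset \mb S^4$. They conjectured that it is the only one up to ambient isometries (see the discussion after Theorem 1.1 in \cite{CS}), in analogy with the Lawson conjecture in $\mb S^3$. The case $(\mk g,\mk e)=(1,0)$ shows that this is false.

\begin{corollary}
There are infinitely many pairwise non-congruent embedded minimal $3$-tori in $\mb S^4$.
\end{corollary}

\begin{remark}
Wang also constructs minimal Seifert manifolds with exceptional fibres, using weighted Hopf actions \cite[Theorem 1.5]{W}. We do not treat those. Our proof uses symmetries of the orbit space that are absent when the weights differ in absolute value.
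\end{remark}

The proof does not use min-max theory. Hypersurfaces invariant under the suspended Hopf action correspond to weighted minimal surfaces in $\mb S^2\times\mb R$. We first solve a Plateau problem and reflect the solution. This gives a weighted minimal surface $M$ of any prescribed genus with two cylindrical ends. Its lift to $\mb S^4$ has a conical singularity at each pole.

We then close each end of $M$ with a rotationally symmetric cap whose tip is at height $\pm T$. Each cap can cover either hemisphere of $\mb S^2$, and the relative position of the two caps decides whether the Euler number is $0$ or $\pm1$. The result can be perturbed to a solution up to a single scalar obstruction $\lambda(T)$. Because the Clifford cone is unstable, $\lambda(T)$ behaves like $e^{-3T/4}\sin(\sqrt7\,T/4+\vartheta)$, and so it has infinitely many zeros. The main point is that $M$ is nondegenerate for \emph{every} genus, which we prove by a nodal domain argument.

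\subsection{Related constructions of minimal hypersurfaces}
The reduction to an orbit space goes back to Hsiang--Lawson \cite{HL}. With two-dimensional orbit spaces, or with isoparametric foliations, it leads to an ODE and yields $S^3$, $S^1\times S^2$ and $T^3$ in $\mb S^4$ \cite{Hs83,Hs87,CS,LW,FT}. Connected sums of copies of $S^1\times S^2$ were obtained by Kapouleas--Zou \cite{KZ} and Ko \cite{Ko}. The suspended Hopf action was used by Wang--Wang--Zhou \cite{WWZ}, and it was combined with dihedral symmetries in \cite{W}. We take this setting from those two papers.

Several other ingredients are borrowed. The reflection construction is Lawson's \cite{Law}, and $M$ is an analogue of his surface $\xi_{\mk g,1}$. The cap is the quotient of Alencar's hypersurface in $\mb R^4$ \cite{Ale}. Hsiang \cite{Hs83} first used oscillation about the suspended Clifford torus to produce infinitely many solutions, in an ODE setting. Carlotto \cite{Car} glued Alencar's hypersurface into deformations of that suspension to obtain minimal hyperspheres in nearly round metrics. Our comparison with rotational Jacobi fields on a fundamental piece is inspired by the work of Kapouleas--Wiygul \cite{KW} on the nullity of $\xi_{\mk g,1}$.

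\section{Isometric group actions and the orbit space}

\subsection{Suspended Hopf action}
Let $S^1$ act on $\mb S^4\subset\mb C^2\times\mb R$ by scalar multiplication on $\mb C^2$. The action fixes the two poles $(0,\pm1)$ and is free elsewhere. Write the other points as $(\zeta\sech\frac\tau2,\tanh\frac\tau2)$ with $\zeta\in\mb S^3$ and $\tau\in\mb R$. Then
\[
g_{\mb S^4}=\tfrac14\sech^2\tfrac\tau2\,\big(4g_{\mb S^3}+d\tau^2\big).
\]
The Hopf map is a Riemannian submersion from $(\mb S^3,4g_{\mb S^3})$ onto the unit sphere $\mb S^2$, with fibres of length $4\pi$. So we have a quotient map
\[
\varpi:\mb S^4\setminus\{(0,\pm1)\}\to N:=\mb S^2\times\mb R .
\]
We always give $N$ the product metric. For a surface $\Sigma\subset N$ with area element $dA$, put
\[
f:=3\log\cosh\tfrac\tau2,\qquad dm:=e^{-f}dA .
\]
Then
\begin{equation}\label{vol}
\mc H^3(\varpi^{-1}(\Sigma))=\tfrac\pi2\, m(\Sigma).
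\end{equation}
By \cite{HL}, $\varpi^{-1}(\Sigma)$ is minimal if and only if $\Sigma$ is stationary for $m$. We then call $\Sigma$ \emph{$f$-minimal}. Equivalently, $\Sigma$ is minimal in the conformal metric $e^{-f}g_N$.

We use longitude $\theta$ and latitude $\psi$ on $\mb S^2$, and we denote the point $\psi=\pi/2$ by $P$. The slice $\{\tau=0\}$ and the vertical cylinders over great circles are $f$-minimal. The cylinder $\mc C:=\{\psi=0\}$ lifts to the suspension of the Clifford torus.

\begin{lemma}\label{euler}
Let $\Sigma\subset N$ be a closed connected embedded surface of genus $\mk g$ with unit normal $\nu$. Suppose that an isometry $\gamma$ of $N$ satisfies $\tau\circ\gamma=-\tau$, $\gamma(\Sigma)=\Sigma$ and $\gamma_*\nu=(-1)^{\mk e}\nu$, where $\mk e\in\{0,1\}$. Then $\varpi^{-1}(\Sigma)\to\Sigma$ is the bundle $Y_{\mk g,\pm\mk e}$.
\end{lemma}

\begin{proof}
The bundle is the pull-back of the Hopf bundle by the projection $\Sigma\to\mb S^2$. Its Euler number is therefore the degree of this projection, up to sign. The set $N\setminus\Sigma$ has two components, and $\gamma$ exchanges the two ends of $N$. If $\mk e=0$, then $\gamma$ preserves each component, so both ends lie in the same one. Hence $\Sigma$ bounds a compact region and the degree is $0$. If $\mk e=1$, then $\gamma$ exchanges the components, so $\Sigma$ separates the ends. Hence $\Sigma$ is homologous to a slice and the degree is $\pm1$.
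\end{proof}

\subsection{Dihedral symmetries and half-turns}\label{sym}
Fix an integer $n\ge2$ and put $a:=\pi/(2n)$. The following involutions of $N$ are isometries that preserve $f$:
\begin{align*}
\sigma(\theta,\psi,\tau)&=(-\theta,\psi,\tau), &
\rho_v(\theta,\psi,\tau)&=(2a-\theta,-\psi,\tau),\\
\rho_h(\theta,\psi,\tau)&=(2a-\theta,\psi,-\tau), &
\iota(\theta,\psi,\tau)&=(\theta,-\psi,-\tau).
\end{align*}
Here $\rho_v$ is the half-turn about the vertical line $\{\theta=a,\psi=0\}$, and $\rho_h$ is the half-turn about the horizontal great circle through $\{\theta=a,\tau=0\}$. They commute, and $\iota=\rho_v\rho_h$. Let $\mc D_n$ be the dihedral group generated by $\sigma$ and by
\[
\rho_v\sigma\rho_v=\rho_h\sigma\rho_h:\ \theta\mapsto4a-\theta .
\]
It contains the rotation $\theta\mapsto\theta+2\pi/n$, and it is normalized by $\rho_v$, $\rho_h$ and $\iota$.

\section{Notations for weighted minimal surfaces}

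\subsection{The Jacobi operator}
For a surface $\Sigma\subset N$ with unit normal $\nu$ and second fundamental form $A$, let $H_f:=-\operatorname{div}_\Sigma\nu+\langle\nabla f,\nu\rangle$. Then $\Sigma$ is $f$-minimal if and only if $H_f=0$. On any surface, the derivative of $H_f$ along the normal variation $\varphi\nu$ is
\[
L\varphi=\Delta\varphi-\langle\nabla f,\nabla\varphi\rangle+V\varphi,\qquad V:=|A|^2+\Ric(\nu,\nu)+\nabla^2f(\nu,\nu).
\]
The operator $L$ is symmetric with respect to $dm$. On an $f$-minimal surface, solutions of $L\varphi=0$ are called \emph{Jacobi fields}. They are real analytic. Every Killing field $K$ of $\mb S^2$ gives a Jacobi field $\langle K,\nu\rangle$. If a group $G$ of isometries preserves $\Sigma$, we call $\varphi$ \emph{equivariant} when the vector field $\varphi\nu$ is $G$-invariant.

We have $f'=\frac32+O(e^{-\tau})$ as $\tau\to+\infty$, so the limiting weight is $f_\infty:=\frac32\tau$. The Jacobi operator of $\mc C$ for this weight is
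\[
L_\infty=\bd_\tau^2+\bd_\theta^2-\tfrac32\bd_\tau+1 .
\]
In the Fourier mode $e^{il\theta}$, its solutions are the exponentials in $\tau$ with exponents
\begin{equation}\label{roots}
\tfrac34\pm\sqrt{l^2-\tfrac7{16}} .
\end{equation}
For $l=0$ these are $\mu$ and $\bar\mu$, where
\[
\mu:=\tfrac34+i\omega,\qquad \omega:=\tfrac{\sqrt7}4 .
\]
For $l\ne0$ they are real and lie outside the interval $(0,\frac32)$. Throughout, an estimate $O(\cdot)$ for a function of $(\theta,\tau)$ also applies to each of its derivatives.

\subsection{Models}
The surfaces that we shall desingularize have the following properties.

\begin{definition}\label{model}
Let $\mk g\ge0$ and $\mk e\in\{0,1\}$. A \emph{model of type $(\mk g,\mk e)$} consists of a connected, properly embedded, $f$-minimal surface $M\subset N$ of genus $\mk g$ with unit normal $\nu$, and a group $G=\mc D_n\cup\gamma\mc D_n$. Here $n\ge2$, and $\gamma$ is an isometric involution that normalizes $\mc D_n$ and satisfies $\tau\circ\gamma=-\tau$. We require that
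\begin{itemize}
\item[(M1)] $M$ is $G$-invariant, $\mc D_n$ preserves $\nu$, and $\gamma_*\nu=(-1)^{\mk e}\nu$;
\item[(M2)] for some $\tau_0$, the set $M\cap\{\tau\ge\tau_0\}$ is a graph $\psi=u_M(\theta,\tau)$ with $u_M=O(e^{-\tau})$, and $\nu$ points towards increasing $\psi$ there;
\item[(M3)] the equivariant Jacobi fields on $M$ that are bounded by a multiple of $e^{3|\tau|/4}$ form a space of dimension at most one.
\end{itemize}
\end{definition}

\begin{lemma}\label{cyl}
The cylinder $\mc C$, with $n=2$ and $\gamma(\theta,\psi,\tau)=(\theta,(-1)^{\mk e}\psi,-\tau)$, is a model of type $(0,\mk e)$.
\end{lemma}

\begin{proof}
Only (M3) needs proof. The Fourier coefficients of a Jacobi field as in (M3) satisfy $\varphi_l''-f'\varphi_l'=(l^2-1)\varphi_l$, and they vanish for odd $l$. Let $\eta_R$ equal $1$ for $|\tau|\le R$, equal $0$ for $|\tau|\ge2R$, and be linear in $|\tau|$ in between. Testing the equation against $\eta_R^2\bar\varphi_le^{-f}$ gives
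\[
(l^2-1)\int\eta_R^2|\varphi_l|^2e^{-f}d\tau\le\int|\eta_R'|^2|\varphi_l|^2e^{-f}d\tau\le C/R .
\]
So $\varphi_l=0$ for $|l|\ge2$. Finally, $\varphi_0$ solves a second order ODE and has a prescribed parity in $\tau$.
\end{proof}

The next lemma turns (M3) into the form needed for gluing. Let $H^k_\delta$ and $L^2_\delta$ be the Sobolev spaces of $(M,dA)$ multiplied by a smooth positive function that equals $e^{\delta|\tau|}$ on the ends. On each end, $L$ differs from $L_\infty$ (in the variable $|\tau|$) by an operator with coefficients $O(e^{-|\tau|})$. We use the following theorem of Lockhart--McOwen \cite{LM}: if $\delta$ is not the real part of an exponent \eqref{roots}, then $L:H^2_\delta\to L^2_\delta$ is Fredholm, and $L_\infty:e^{\delta\tau}H^2(\mc C)\to e^{\delta\tau}L^2(\mc C)$ is an isomorphism. Since $dm$ is comparable to $e^{-3|\tau|/2}dA$, the range of $L$ consists of the functions that are $dm$-orthogonal to all Jacobi fields in $L^2_{3/2-\delta}$. By averaging over $G$, the same holds within the class of equivariant functions.

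\begin{lemma}\label{J}
Let $(M,G)$ be a model. Then
\begin{itemize}
\item[(i)] there is an equivariant Jacobi field $J$ with $J=\re(ce^{\mu\tau})+O(e^{\tau/2})$ as $\tau\to+\infty$, for some $c\in\mb C\setminus\{0\}$;
\item[(ii)] every equivariant Jacobi field with $|\varphi|\le Ce^{|\tau|/2}$ vanishes.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mc K$ be the space of equivariant Jacobi fields in $L^2_1$. Let $\chi_0(\tau)$ be a cut-off function supported in $\{\tau>\tau_0\}$ and equal to $1$ for large $\tau$.

If $\varphi\in\mc K$, elliptic estimates give $\varphi=O(e^\tau)$ on the upper end, so $L_\infty(\chi_0\varphi)=O(1)$. Hence there is $\varphi'\in e^{\tau/2}H^2(\mc C)$ with $L_\infty(\chi_0\varphi-\varphi')=0$, and $\varphi'=O(e^{\tau/2})$ by elliptic estimates. By its growth at $\pm\infty$, the function $\chi_0\varphi-\varphi'$ involves only exponents with real part in $[\frac12,1]$. These are $\mu$ and $\bar\mu$. Thus $|\varphi|\le Ce^{3|\tau|/4}$, and (M3) gives $\dim\mc K\le1$.

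For $c\in\mb C$, let $j_c$ be the equivariant extension of $\chi_0\re(ce^{\mu\tau})$ to $M$. Then $Lj_c=O(e^{-|\tau|/4})$ lies in $L^2_{1/2}$. The map $c\mapsto Lj_c$ is real linear on a two-dimensional space, so $Lj_c$ is $dm$-orthogonal to $\mc K$ for some $c\ne0$. We can then solve $L\varphi'=-Lj_c$ with $\varphi'\in H^2_{1/2}$ equivariant, and $J:=j_c+\varphi'$ satisfies (i). It follows that $\mc K=\mb RJ$. Since $c\neq0$, this implies (ii).
\end{proof}

\subsection{The rotationally symmetric cap}
The following surface is the quotient of Alencar's hypersurface \cite{Ale}. We derive the properties that we need.

\begin{lemma}\label{cap}
There is a properly embedded $f_\infty$-minimal disc $\mc A\subset N$, invariant under $\theta\mapsto\pm\theta+\mathrm{const}$, such that
\begin{itemize}
\item[(i)] $\mc A$ is the union of its tip $(P,0)$ and a graph $\psi=v(\tau)\in(-\frac\pi2,\frac\pi2)$ over $\tau<0$;
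\item[(ii)] $v=\re(be^{\mu\tau})+O(e^{3\tau/2})$ as $\tau\to-\infty$, for some $b\in\mb C\setminus\{0\}$;
\item[(iii)] if a $\mc D_n$-invariant Jacobi field of $\mc A$, for the weight $f_\infty$ and with $n\ge2$, vanishes at the tip and tends to $0$ at infinity, then it vanishes identically.
\end{itemize}
\end{lemma}

\begin{proof}
Over a small disc centred at $P$, the implicit function theorem gives a unique small $f_\infty$-minimal vertical graph with zero boundary values. It is rotationally symmetric by uniqueness. Translate it so that it passes through $(P,0)$. Put $r=\frac\pi2-\psi$, and parametrize the profile curve by arclength $s$ from the tip. The curve is a geodesic for the length element $\sin r\,e^{-3\tau/2}ds$, so for an angle function $\beta$,
\[
r'=\cos\beta,\qquad\tau'=-\sin\beta,\qquad\beta'=\tfrac32\cos\beta-\cot r\sin\beta .
\]
Near the tip, $\beta=\frac34s+O(s^2)$. We compute
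\[
(\sin r\sin\beta)'=\tfrac32\sin r\cos^2\beta\ge0 .
\]
Hence the solution exists for all $s>0$, and for $s\geq 1$ the pair $(r,\beta)$ stays in a compact subset of $(0,\pi)^2$. On its limit set we have $\beta\equiv\frac\pi2$, and therefore $r\equiv\frac\pi2$. Since $\tau'<0$, this proves (i), and it shows that $(v,v_\tau)\to0$ as $\tau\to-\infty$.

The function $v$ solves
\[
\frac{v_{\tau\tau}}{1+v_\tau^2}-\tfrac32v_\tau+\tan v=0 .
\]
So $\xi:=v_\tau-\bar\mu v$ never vanishes, and $\xi_\tau/\xi=\mu+O(|\xi|)$ as $\tau\to-\infty$. This first shows that $\xi$ decays exponentially. It then shows that $\log\xi-\mu\tau$ converges, with error $O(e^{3\tau/4})$. Since $\omega v=\im\xi$, we get (ii).

A rotation of $\mb S^2$ about an axis in the equatorial plane gives the Jacobi field $h(s)\cos\theta$, where $h=\sin\beta$. We have $h>0$ for $s>0$, $h\sim\frac34s$ at the tip, and $h\to1$ at infinity. Let $\varphi=\sum_{l\in n\mb Z}\varphi_l(s)e^{il\theta}$ be as in (iii). For $|l|\ge2$, the quotient $q=\varphi_l/h$ satisfies an equation of the form
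\[
q''+p(s)q'-\frac{l^2-1}{\sin^2r}\,q=0 .
\]
It tends to $0$ at infinity. It also tends to $0$ at the tip, because $\varphi_l=O(s^2)$ by smoothness. The maximum principle gives $q=0$. Finally, $\varphi_0$ is a smooth radial solution with $\varphi_0(0)=0$. Integrating $(e^{-f_\infty}\sin r\,\varphi_0')'=-Ve^{-f_\infty}\sin r\,\varphi_0$ from the tip and applying Gronwall's inequality gives $\varphi_0=0$.
\end{proof}

\section{Singular minimal hypersurfaces of Lawson type in $\mb S^4$}

In this section we construct models of every type. Fix $n\ge2$ and keep the notation of Section \ref{sym}.

\subsection{The Plateau problem}
Let $\mc T\subset\mb S^2$ be the triangle $\{|\theta|\le a,\ \psi\ge0\}$. Its vertices are $P$ and the two points $Q_\pm$ with $(\theta,\psi)=(\pm a,0)$. We identify them with points of $\mb S^2\times\{0\}$. Let $\Pi:=\mc T\times[0,\infty)$. The reflections in the four faces of $\Pi$ preserve $f$, and they generate a group $W$ of order $8n$ with fundamental chamber $\Pi$. Let $\Lambda\subset\bd\Pi$ be the contour formed by the horizontal arcs $PQ_\pm$ and the vertical rays $\{Q_\pm\}\times[0,\infty)$. The half-turns about the four edges of $\Lambda$ generate the orientation-preserving subgroup $W^+<W$. It has order $4n$ and contains $\rho_v$ and $\rho_h$.

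We need a second coordinate system $(y,t)$ on $\mb S^2$, defined by
\[
(\cos\psi\cos\theta,\ \cos\psi\sin\theta,\ \sin\psi)=(\cos y\cos t,\ \sin y,\ \cos y\sin t),\qquad |y|<\tfrac\pi2 .
\]
Then $K:=\bd_t$ extends to a Killing field of $\mb S^2$, and $\sigma$ acts by $y\mapsto-y$. In these coordinates,
\[
\mc T=\Big\{|y|\le a,\ \ 0\le t\le\arccos\frac{\tan|y|}{\tan a}\Big\}.
\]
So the projection $(y,t,\tau)\mapsto(y,\tau)$ maps $\Pi$ onto the half-strip $\mc S:=[-a,a]\times[0,\infty)$. It maps $\Lambda$ homeomorphically onto $\bd\mc S$, and it maps the interior of $\Pi$ into the interior of $\mc S$.

\begin{proposition}\label{plateau}
There is an $f$-minimal surface $D\subset\Pi$ with boundary $\Lambda$ such that
\begin{itemize}
\item[(i)] $M:=\bigcup_{g\in W^+}g(D)$ is a smooth, connected, properly embedded, $f$-minimal surface of genus $n-1$, and $m(M)<4\pi+2\pi^2$;
\item[(ii)] $D$ is the graph $t=t(y,\tau)$ of a continuous function on $\mc S$, and $\sigma(D)=D$;
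\item[(iii)] $M$ satisfies \emph{(M2)} for the unit normal $\nu$ that points towards increasing $t$ along $D$.
\end{itemize}
\end{proposition}

We use standard facts about two-dimensional mod $2$ chains in a $3$-manifold \cite{Fed,Sim}. A mass minimizer is a smooth embedded surface away from its boundary. A sequence of minimizers with fixed boundary and locally bounded mass subconverges to a minimizer, and the masses converge. We also use two forms of Allard's theorem \cite{All}. A stationary integral varifold is smooth near a point of density one, and varifold convergence of minimal surfaces to a smooth surface with multiplicity one is smooth convergence.

\begin{proof}
{\bf Step 1}. {\it Existence.}
Let $Z_0$ be the union of the two faces $\Pi\cap\{\tau=0\}$ and $\Pi\cap\{\psi=0\}$. Then $\bd Z_0=\Lambda$ and $4n\,m(Z_0)=4\pi+2\pi^2$. We minimize $m$ among locally rectifiable mod $2$ chains in $N$ with boundary $\Lambda$. The folding map $N\to N/W=\Pi$ is $1$-Lipschitz, preserves $f$ and fixes $\Lambda$. So there is a minimizer $Z$ whose support $D$ lies in $\Pi$. Write $Z=Z_0+\bd E$ with $E\subset\Pi$. Removing balls from $E$ shows that the unweighted area of $Z$ in unit balls is uniformly bounded.

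Each face of $\Pi$ lies in a totally geodesic $f$-minimal surface $\mc P$, and $\Pi$ lies on one side of $\mc P$. By the strong maximum principle, $D\cap(\mc P\setminus\Lambda)$ is open and closed in $\mc P\setminus\Lambda$. The latter set is connected and is not contained in $\Pi$. Hence $D\setminus\Lambda$ lies in the interior of $\Pi$. The same argument applies to any minimizer supported in $\Pi$, so $Z_0$ is not a minimizer and $m(Z)<m(Z_0)$.

\medskip
{\bf Step 2}. {\it Smoothness of $M$.}
The varifold $\mc V:=\sum_{g\in W^+}g_\#|Z|$ is stationary for $m$. Indeed, for a compactly supported vector field $X$ we have $\delta\mc V(X)=\delta|Z|(X')$, where $X'=\sum_{g\in W^+}g^*X$. The flow of $X'$ commutes with $W^+$. It therefore preserves the axes of the half-turns and fixes the vertices of $\Lambda$, so it preserves $\Lambda$. Since $Z$ is minimizing, $\delta|Z|(X')=0$.

Fix $x\in\Lambda$. In normal coordinates at $x$, both $\Pi$ and $\Lambda$ are exact cones. The blow-ups of $Z$ at $x$ subconverge to an area-minimizing chain $Z_x$ in $\mb R^3$. The images of $|Z_x|$ under the stabilizer of $x$ in $W^+$ overlap in a null set, and their sum is a tangent cone of $\mc V$. So $Z_x$ is a cone. The link of $\Pi$ contains no great circle. Hence the link of $Z_x$ is a finite union of great circle arcs in the link of $\Pi$, joining the two points of the link of $\Lambda$. There are two cases.
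\begin{itemize}
\item If $x$ is not a vertex, then $Z_x$ is a nonempty union of half-planes in a right-angled wedge. Two such half-planes meet at an angle less than $\pi$, and cutting across the corner would reduce area. So there is only one. The stabilizer has order $2$.
\item If $x$ is a vertex, then the link of $\Pi$ is a triangle in an open hemisphere, and the only possible arc is one of its sides. At $P$ this side has length $\pi/n$ and the stabilizer has order $2n$. At $Q_\pm$ it has length $\pi/2$ and the stabilizer has order $4$.
\end{itemize}
In each case $\mc V$ has density one at $x$, so $M=\spt\mc V$ is smooth near $x$. The sets $g(D\setminus\Lambda)$ lie in distinct open chambers. Thus $M$ is smooth and properly embedded.

Near a point of $\Lambda$, the images of $\Lambda$ cut $M$ into $2$, $2n$ or $4$ sectors, and exactly one of them lies in $\Pi$. So only one component of $D\setminus\Lambda$ accumulates at $\Lambda$. Any other component would be a cycle, which could be removed from $Z$. Hence $D\setminus\Lambda$ is connected. Since $W^+$ is generated by the half-turns about the edges of $D$, the surface $M$ is connected too.

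\medskip
{\bf Step 3}. {\it The end.}
Let $t_*$ be the upper limit of $t$ on $D$ as $\tau\to\infty$, and suppose that $t_*>0$. Suitable vertical translates of $Z$ converge to a minimizer $Z_\infty$ for the weight $f_\infty$, with boundary $\{Q_\pm\}\times\mb R$. Its support lies in $(\mc T\times\mb R)\cap\{t\le t_*\}$ and contains a point with $t=t_*$. The surface $\{t=t_*\}$ is half of a vertical cylinder over a great circle. It is $f_\infty$-minimal and disjoint from $\bd Z_\infty$. By the strong maximum principle it lies in $\spt Z_\infty\subset\mc T\times\mb R$, which is false. So $t_*=0$.

By the constancy theorem, the translates of $Z$ therefore converge to the strip $\{\psi=0,|\theta|\le a\}$. Hence the translates of $M$ converge to $\mc C$ with multiplicity one. By Allard's theorem, the upper end of $M$ is a graph $\psi=u_M(\theta,\tau)$, and $u_M\to0$ with all its derivatives.

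Since $\mc C$ is $f$-minimal, $u_M$ solves a homogeneous linear equation $\widetilde Lu_M=0$ whose coefficients converge to those of $L_\infty$. Moreover, $u_M\ge0$ for $|\theta|\le a$, and $u_M=0$ for $\theta=\pm a$. Let $\kappa=\frac{19}{10}$. Since $a\le\frac\pi4$, the function $\cos\kappa\theta$ has a positive lower bound on $[-a,a]$. We have
\[
L_\infty(e^{-\tau}\cos\kappa\theta)=(\tfrac72-\kappa^2)e^{-\tau}\cos\kappa\theta,\qquad L_\infty\cos\kappa\theta=(1-\kappa^2)\cos\kappa\theta,
\]
and $\kappa^2>\frac72$. So for $\tau_0$ large and all $C,\varepsilon>0$, the function $U=(Ce^{-\tau}+\varepsilon)\cos\kappa\theta$ satisfies $U>0$ and $\widetilde LU<0$ on $[-a,a]\times[\tau_0,\infty)$. Thus $u_M/U$ has no positive interior maximum. Choose $C$ so that $u_M\le U$ at $\tau=\tau_0$ for all $\varepsilon$, and let $\varepsilon\to0$. This gives $u_M\le Ce^{-\tau}$ for $|\theta|\le a$. Symmetry and Schauder estimates now give $u_M=O(e^{-\tau})$.

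\medskip
{\bf Step 4}. {\it The graph property.}
Let $D_1,D_2\in\{D,\sigma(D)\}$. Let $d$ be the supremum of $t(x_1)-t(x_2)$ over all pairs $x_i\in D_i$ with the same projection to $\mc S$, and suppose that $d>0$. By Step 3, the supremum is attained. Let $D_2+d$ denote the translate of $D_2$ by $d$ in the $t$ direction. Then $D_1$ meets $D_2+d$, but it misses $D_2+d'$ for every $d'>d$. The intersection lies over the interior of $\mc S$, because over $\bd\mc S$ both $D_i$ coincide with $\Lambda$.

Two minimal surfaces that share an interior point either coincide near it or meet transversally at nearby points. A transverse intersection would persist for $d'$ slightly larger than $d$. So $D_1\cap(D_2+d)$ is open and closed in the connected set $D_1\setminus\Lambda$. Taking closures gives $\Lambda\subset D_2+d$, which is false. Hence $d\le0$.

With $D_1=D_2=D$, this says that the projection $D\to\mc S$ is injective. It is proper, and it is open over the interior of $\mc S$ by invariance of domain. So it is a homeomorphism. The other choices of $D_1,D_2$ then give $\sigma(D)=D$. This proves (ii). Since $K=\cos\theta\,\bd_\psi$ along $\{\psi=0\}$, Step 3 gives (iii).

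Finally, $M$ is two-sided because $N$ is simply connected. Add one point to each of its two ends. The copies of $D$ then form a cell decomposition with $4n$ faces, $8n$ edges and $2n+4$ vertices. The vertices are $2$ images of $P$, $2n$ images of $Q_\pm$, and the $2$ added points. The Euler characteristic is $4-2n$, so the genus is $n-1$. The area bound follows from Step 1.
\end{proof}

\subsection{Jacobi fields}
The reflection $\sigma$ normalizes $W^+$ and preserves $D$ and $K$. So it preserves $M$ and $\nu$. The half-turns $\rho_v$ and $\rho_h$ reverse $\nu$, since their axes lie in $M$. Therefore $\mc D_n$ and $\iota$ preserve $\nu$. Thus (M1) holds with
\begin{equation}\label{gamma}
\gamma=\iota\quad\text{if }\mk e=0,\qquad\qquad\gamma=\rho_h\quad\text{if }\mk e=1 .
\end{equation}
To verify (M3) we use the following comparison principle.

\begin{lemma}\label{compare}
Let $h$ and $\varphi$ be Jacobi fields on $M$. Suppose that $h>0$ on a connected open set $O\subset M$, and that $|\varphi|\le Ce^{3|\tau|/4}$. If there is a nonempty open set $U\subset O$ such that $\varphi\ne0$ in $U$ and $\varphi=0$ on $\bd U$, then $\varphi$ is a constant multiple of $h$ on $M$.
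\end{lemma}

\begin{proof}
Put $\mc Q(\xi)=\int(|\nabla\xi|^2-V\xi^2)\,dm$. Since $Lh=0$, every Lipschitz function $\xi$ with compact support in $O$ satisfies $\mc Q(\xi)=\int h^2|\nabla(\xi/h)|^2dm$. Let $\tilde\varphi=\varphi\mathbf 1_U$, and let $\eta_R$ be as in Lemma \ref{cyl}. The function $\eta_R\tilde\varphi$ is an $H^1$-limit of such functions $\xi$, obtained by truncating $\tilde\varphi$ at small levels. Fatou's lemma and the equation $L\varphi=0$ give
\[
\int_Oh^2\big|\nabla(\eta_R\tilde\varphi/h)\big|^2dm\le\mc Q(\eta_R\tilde\varphi)=\int|\nabla\eta_R|^2\tilde\varphi^2\,dm\le C/R .
\]
Letting $R\to\infty$ shows that $\tilde\varphi/h$ is constant on $O$. So $\varphi$ is a multiple of $h$ on $U$, and hence on $M$ by analyticity.
\end{proof}

Let $D^+:=D\cap\{y\ge0\}$. This is a closed half-strip. Its boundary consists of two proper rays starting at $P$: the mirror curve $\Lambda^0:=D\cap\{y=0\}$, and $\Lambda^+:=\Lambda\cap\{y\ge0\}$. Put
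\[
O_1:=D\setminus\Lambda,\qquad O_2:=\bigcup_{g\in\{1,\rho_v,\rho_h,\iota\}}g(D^+\setminus\Lambda^0)=M\cap\{0<\theta<2a\}.
\]
Both sets are open in $M$ and connected. Consider the bounded Jacobi fields $h_1:=\langle K,\nu\rangle$ and $h_2:=\langle\bd_\theta,\nu\rangle$.

\begin{lemma}\label{positive}
For $j=1,2$ we have $h_j>0$ on $O_j$, and no nonzero multiple of $h_j$ is $\mc D_n$-invariant.
\end{lemma}

\begin{proof}
By Proposition \ref{plateau}, $h_1\ge0$ on $O_1$, and $h_1>0$ far out on the end of $D$. The strong maximum principle gives $h_1>0$ on $O_1$. The images of $K$ under the $n$ rotations in $\mc D_n$ sum to zero, so no nonzero multiple of $h_1$ is invariant.

The function $h_1$ is even under $\sigma$. The function $h_2$ is odd under $\sigma$, and it is even under $\rho_v$ and $\rho_h$. In particular, $h_2=0$ on $\Lambda^0$. The tangent plane of $M$ at $Q_+$ is normal to $\bd_\theta$, so $h_2\not\equiv0$. This proves the second assertion for $h_2$.

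Consider a point of $\Lambda^+$ that is not a vertex. The cross-section of $\Pi$ normal to the edge is the quadrant spanned by $-e_1$ and $e_2$. Here $e_1=\bd_\theta/|\bd_\theta|$, while $e_2=\bd_\tau$ on the horizontal edge and $e_2=\bd_\psi$ on the vertical edge. So the inward conormal of $D$ is $-\cos\beta\,e_1+\sin\beta\,e_2$ for some $\beta\in[0,\frac\pi2]$. The face $\Pi\cap\{\theta=a\}$ lies on the side of $D$ where $t$ is larger. Hence $\nu=\sin\beta\,e_1+\cos\beta\,e_2$. This shows that $h_2\ge0$ on $\Lambda^+$.

If $U=D^+\cap\{h_2<0\}$ were nonempty, it would be an open subset of $O_1$ with $h_2=0$ on $\bd U$. By Lemma \ref{compare}, $h_2$ would be a multiple of $h_1$, contrary to their parities under $\sigma$. So $h_2\ge0$ on $D^+$, and hence on $O_2$. The strong maximum principle gives $h_2>0$ on $O_2$.
\end{proof}

\begin{theorem}\label{nondeg}
For every $n\ge2$ and $\mk e\in\{0,1\}$, the surface $M$ with the involution \eqref{gamma} is a model of type $(n-1,\mk e)$.
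\end{theorem}

\begin{proof}
It remains to prove (M3). Let $\mc K$ be the space in (M3). Its elements are $\mc D_n$-invariant. So Lemmas \ref{compare} and \ref{positive} give the following.
\begin{itemize}
\item[$(*)$] If $\varphi\in\mc K$, there is no nonempty open subset $U$ of $O_1$ or of $O_2$ such that $\varphi\ne0$ in $U$ and $\varphi=0$ on $\bd U$.
\end{itemize}
Since $\rho_v$ normalizes $\mc D_n$ and commutes with $\gamma$, we can split $\mc K=\mc K^+\oplus\mc K^-$ according to the parity under $\rho_v$.

\medskip
{\bf Step 1}. {\it $\mc K^-=0$.}
Let $\varphi\in\mc K^-$. For both values of $\mk e$, the function $\varphi$ is odd under $\rho_h$ as well as under $\rho_v$. So it vanishes on $\Lambda^+$, and by $\sigma$-invariance on all of $\Lambda$. By $(*)$, the set $O_1\cap\{\varphi\ne0\}$ is empty. Hence $\varphi=0$.

\medskip
{\bf Step 2}. {\it If $0\ne\varphi\in\mc K^+$, every component $U$ of $D^+\setminus\{\varphi=0\}$ meets both $\Lambda^+$ and $\Lambda^0$.}
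We have $\varphi\circ\rho_h=(-1)^{\mk e}\varphi$, so $|\varphi|$ is invariant under $\sigma$, $\rho_v$ and $\rho_h$. If $U$ misses $\Lambda^+$, then $U\cup\sigma(U)$ is an open subset of $O_1$ that violates $(*)$. If $U$ misses $\Lambda^0$, then the union of its images under $\{1,\rho_v,\rho_h,\iota\}$ is an open subset of $O_2$ that violates $(*)$.

\medskip
{\bf Step 3}. {\it $\dim\mc K^+\le1$.}
The tangent plane of $M$ at $P$ is horizontal. So the polar coordinates $(r,\theta)$ of $\mb S^2$ about $P$ are local coordinates on $M$, in which $D^+$ is the sector $0\le\theta\le a$. The lowest order Taylor term at $P$ of a nonzero $\varphi\in\mc K^+$ is a harmonic polynomial. It is even under $\theta\mapsto-\theta$, and it has parity $(-1)^{\mk e}$ under $\theta\mapsto\frac\pi n-\theta$. So it is a multiple of
\[
r^{kn}\cos(kn\theta),\qquad k\ge0,\quad k\equiv\mk e \pmod 2 .
\]
Suppose that $\dim\mc K^+\ge2$. Then some nonzero $\varphi\in\mc K^+$ has $k\ge2$. In this case $\varphi(P)=0$, and $\cos(kn\theta)$ takes both signs on $(0,a)$. So there are angles $0<\theta_1<\theta_2<a$ such that $\varphi$ has opposite signs on the short arcs $\{\theta=\theta_j,\ 0<r<\varepsilon\}$. These arcs lie in distinct components $U_1,U_2$ of $D^+\setminus\{\varphi=0\}$.

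By Step 2, an initial part of the second arc extends within $U_2$ to a simple path from $P$ to another point of $\Lambda^0$. We may assume that only the endpoints of this path lie on $\bd D^+$. Together with a segment of $\Lambda^0$, the path bounds a closed disc in $D^+$. This disc meets $\Lambda^+$ only at $P$, and it contains an initial part of the first arc. The connected set $U_1$ is disjoint from the path, so it lies in the disc. Thus $U_1$ misses $\Lambda^+$, contrary to Step 2.
\end{proof}

\section{Embedded minimal principal $S^1$-bundles in $\mb S^4$}

Fix a model $(M,G)$ of type $(\mk g,\mk e)$. Let $J$ and $c$ be as in Lemma \ref{J}, and let $\mc A$, $v$ and $b$ be as in Lemma \ref{cap}. In this section $T$ is a large real parameter, and all constants are independent of $T$.

\subsection{Approximate solutions}
Fix a smooth function $\chi:\mb R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $\chi_T(\tau)=\chi(\tau-T/2)$. Let $\Sigma_T$ be the closed $G$-invariant surface whose part in $\{\tau\ge0\}$ consists of $M\cap\{0\le\tau\le T/2\}$, the graph
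\[
\psi=u_T(\theta,\tau):=(1-\chi_T(\tau))\,u_M(\theta,\tau)+\chi_T(\tau)\,v(\tau-T),\qquad T/2\le\tau<T,
\]
and the tip $o_T:=(P,T)$. The surface $\Sigma_T$ is smooth, connected and embedded, and it has genus $\mk g$. Its unit normal $\nu$, chosen to agree with that of $M$ in the middle, satisfies (M1).

As $T\to\infty$, any sequence of vertical translates of $\Sigma_T$ with nonempty limit subconverges smoothly to a copy of $M$, $\mc C$ or $\mc A$. So the surfaces $\Sigma_T$ have uniformly bounded geometry, tubular neighbourhoods of uniform width, and uniformly bounded area in slabs of unit height.

Let $L_T$ and $H_T$ denote the operator $L$ and the function $H_f$ of $\Sigma_T$. Fix $\alpha\in(0,1)$. On equivariant functions we use the norms
\[
\|\varphi\|_{k,\alpha}:=\sup_{x\in\Sigma_T}w(x)^{-1}\|\varphi\|_{C^{k,\alpha}(B_1(x))},\qquad w:=e^{(|\tau|-T)/2}\le1 .
\]
Put $v_T(\tau):=\re(be^{\mu(\tau-T)})$.

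\begin{lemma}\label{error}
We have $H_T=0$ on $\{|\tau|\le T/2\}$, and
\begin{align}
H_T&=L_\infty(\chi_Tv_T)+O(e^{-T/2})&&\text{on }\{T/2\le\tau\le T/2+1\},\label{e1}\\
H_T&=O\big(e^{-\tau}e^{3(\tau-T)/4}\big)&&\text{on }\{\tau\ge T/2+1\}.\label{e2}
\end{align}
In particular, $\|H_T\|_{0,\alpha}\le Ce^{-T/8}$.
\end{lemma}

\begin{proof}
On the annulus in \eqref{e1} we have $v_T=O(e^{-3T/8})$, $u_T=\chi_Tv_T+O(e^{-T/2})$ and $f'=\frac32+O(e^{-T/2})$. The terms of $H_f$ that are nonlinear in $u_T$ are $O(e^{-3T/4})$. This gives \eqref{e1}. On the region in \eqref{e2} the surface is $f_\infty$-minimal, so $H_T=(f'-\frac32)\langle\bd_\tau,\nu\rangle$, and Lemma \ref{cap}(ii) applies. The last bound follows because $w$ is comparable to $e^{-T/4}$ on the annulus.
\end{proof}

\subsection{Solving the equation up to one obstruction}
Fix a smooth, compactly supported, equivariant function $\zeta$ on $M$ with $\int_M\zeta J\,dm=1$. For large $T$ we regard $\zeta$ as a function on $\Sigma_T$.

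\begin{proposition}\label{linear}
For $T$ large and every equivariant $F\in C^{0,\alpha}(\Sigma_T)$, there is a unique pair of an equivariant $\varphi\in C^{2,\alpha}(\Sigma_T)$ and a number $\lambda\in\mb R$ such that
\[
L_T\varphi-\lambda\zeta=F,\qquad\varphi(o_T)=0 .
\]
Moreover, $\|\varphi\|_{2,\alpha}+e^{T/2}|\lambda|\le C\|F\|_{0,\alpha}$.
\end{proposition}

\begin{proof}
The operator $L_T$ has index zero on equivariant functions. We have imposed one condition and added one unknown, so it suffices to prove the estimate. Suppose that it fails. By Schauder estimates, there are then $T_i\to\infty$ and solutions $(\varphi_i,\lambda_i,F_i)$ with
\[
\sup(|\varphi_i|/w)+e^{T_i/2}|\lambda_i|=1,\qquad\|F_i\|_{0,\alpha}\to0 .
\]
We pass to subsequences freely. The functions $e^{T_i/2}\varphi_i$ converge in $C^2_{\rm loc}(M)$ to an equivariant function $\varphi=O(e^{|\tau|/2})$. It satisfies $L\varphi=\bar\lambda\zeta$, where $\bar\lambda=\lim e^{T_i/2}\lambda_i$. Multiply by $J$ and integrate by parts over $\{|\tau|\le R\}$. The boundary terms are $O(e^{R/2+3R/4-3R/2})$, which tends to $0$. So $\bar\lambda=0$, and then $\varphi=0$ by Lemma \ref{J}(ii).

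Hence there are points $x_i$ with $|\varphi_i(x_i)|/w(x_i)\to1$ and $|\tau(x_i)|\to\infty$. By symmetry we may take $\tau(x_i)>0$. There are two cases.

If $T_i-\tau(x_i)$ stays bounded, translate by $-T_i$. Then $\varphi_i$ converges to a nonzero $\mc D_n$-invariant Jacobi field on $\mc A$ that vanishes at the tip and is bounded by $e^{\tau/2}$. This contradicts Lemma \ref{cap}(iii).

If $T_i-\tau(x_i)\to\infty$, translate by $-\tau(x_i)$. Then $\varphi_i/w(x_i)$ converges to a nonzero solution of $L_\infty\varphi=0$ on $\mc C$ that is bounded by $e^{\tau/2}$. This is impossible, because no exponent \eqref{roots} has real part $\frac12$.
\end{proof}

For small $\varphi$, write the weighted mean curvature of the normal graph $\exp(\varphi\nu)$ over $\Sigma_T$ as $H_T+L_T\varphi+R_T(\varphi)$. By the uniformly bounded geometry, the remainder $R_T$ satisfies uniform quadratic estimates on unit balls. Since $w\le1$, these give
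\[
\|R_T(\varphi)-R_T(\varphi')\|_{0,\alpha}\le C\big(\|\varphi\|_{2,\alpha}+\|\varphi'\|_{2,\alpha}\big)\|\varphi-\varphi'\|_{2,\alpha}.
\]
Apply Proposition \ref{linear} with $F=-H_T-R_T(\varphi)$. By Lemma \ref{error}, this defines a contraction of a small ball whose radius is independent of $T$. Its fixed point gives an equivariant function $\varphi_T$ and a number $\lambda(T)$ with
\begin{equation}\label{solution}
H_T+L_T\varphi_T+R_T(\varphi_T)=\lambda(T)\zeta,\qquad\|\varphi_T\|_{2,\alpha}\le Ce^{-T/8}.
\end{equation}
For nearby values of $T$, identify the surfaces $\Sigma_T$ by equivariant diffeomorphisms that depend smoothly on $T$ and preserve the tips. The contraction then depends continuously on $T$. Hence $\lambda(T)$ is continuous.

\subsection{The obstruction}

\begin{proposition}\label{obstruction}
Let $\vartheta=\arg(c/b)$. As $T\to\infty$,
\[
\lambda(T)=32\pi\omega|bc|\,e^{-3T/4}\sin(\omega T+\vartheta)+O(e^{-13T/16}).
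\]
\end{proposition}

\begin{proof}
Define an equivariant function $J_T$ on $\Sigma_T$ as follows. On $\{|\tau|\le T/2\}$ it equals $J$. On $\{\tau\ge T/2\}$ it equals $(1-\chi(\tau-3T/4))J(\theta,\tau)$, where $J$ is transplanted by the coordinates $(\theta,\tau)$. Multiplying \eqref{solution} by $J_T$ and integrating gives
\[
\lambda(T)=\int H_TJ_T\,dm+\int\varphi_T\,L_TJ_T\,dm+\int R_T(\varphi_T)J_T\,dm .
\]
The integrands are $G$-invariant, so each integral is twice the integral over $\{\tau\ge0\}$. There we have
\[
|J_T|\le Ce^{3\tau/4},\qquad dm\le Ce^{-3\tau/2}dA,\qquad|\varphi_T|\le Ce^{-T/8}e^{(\tau-T)/2}.
\]

{\it The third integral.} Since $|R_T(\varphi_T)|\le Ce^{-T/4}e^{\tau-T}$, this integral is bounded by
\[
Ce^{-5T/4}\int_0^{3T/4+1}e^{\tau/4}\,d\tau\le Ce^{-17T/16}.
\]

{\it The second integral.} We have $L_TJ_T=0$ for $\tau\le T/2$. For $T/2\le\tau\le3T/4$ we have $u_T-u_M=O(e^{3(\tau-T)/4})$, and therefore $|L_TJ_T|\le Ce^{3(\tau-T)/4}e^{3\tau/4}$. This region contributes at most
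\[
Ce^{-T/8}e^{-3T/4}\int_{T/2}^{3T/4}e^{(\tau-T)/2}\,d\tau\le Ce^{-T}.
\]
For $3T/4\le\tau\le3T/4+1$ we have $|\varphi_T|\le Ce^{-T/4}$, $|L_TJ_T|\le Ce^{9T/16}$ and $dm\le Ce^{-9T/8}dA$. This region contributes $O(e^{-13T/16})$.

{\it The first integral.} By \eqref{e2}, the region $\tau\ge T/2+1$ contributes $O(e^{-5T/4})$. Put $j:=\re(ce^{\mu\tau})$. On the annulus $T/2\le\tau\le T/2+1$ we have \eqref{e1}, together with
\[
J_T=j+O(e^{T/4}),\qquad dm=8e^{-3\tau/2}\big(1+O(e^{-3T/8})\big)\,d\theta\,d\tau .
\]
Hence
\[
\int H_TJ_T\,dm=32\pi\int_{T/2}^{T/2+1}L_\infty(\chi_Tv_T)\,j\,e^{-3\tau/2}\,d\tau+O(e^{-7T/8}).
\]
Since $L_\infty j=0$, the integrand on the right is the derivative of $e^{-3\tau/2}\big((\chi_Tv_T)'j-\chi_Tv_Tj'\big)$. So the integral equals the constant Wronskian
\[
e^{-3\tau/2}\big(v_T'j-v_Tj'\big)=\omega|bc|\,e^{-3T/4}\sin(\omega T+\vartheta).
\]
Adding the three contributions proves the proposition.
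\end{proof}

\subsection{Proof of Theorem \ref{main}}
{\bf Part I}. {\it Necessity.}
By Hantzsche's theorem \cite{Han}, if a closed $3$-manifold embeds smoothly in $S^4$, then the torsion subgroup of its first homology has the form $B\oplus B$. For $\mk e\ne0$, the torsion subgroup of $H_1(Y_{\mk g,\mk e};\mb Z)$ is cyclic of order $|\mk e|$. Hence $|\mk e|\le1$.

\medskip
{\bf Part II}. {\it Existence.}
Let $\mk e\in\{0,1\}$. Take the model of type $(\mk g,\mk e)$ given by Theorem \ref{nondeg} with $n=\mk g+1$ if $\mk g\ge1$, and by Lemma \ref{cyl} if $\mk g=0$. The surface $M$ does not depend on $\mk e$. By Proposition \ref{obstruction} and the intermediate value theorem, for every large integer $k$ the function $\lambda$ has a zero
\[
T_k=\frac{k\pi-\vartheta}{\omega}+o(1).
\]
By \eqref{solution}, the normal graph $S_k$ of $\varphi_{T_k}$ over $\Sigma_{T_k}$ is $f$-minimal, and it is smooth by elliptic regularity. Since $\varphi_{T_k}$ is small in $C^2$ and the tubular neighbourhoods have uniform width, $S_k$ is embedded. It is closed and connected, has genus $\mk g$, and satisfies (M1). So
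\[
\Gamma_k:=\varpi^{-1}(S_k)
\]
is a closed embedded minimal hypersurface of $\mb S^4$ that avoids the poles. Lemma \ref{euler} gives (i).

\medskip
{\bf Part III}. {\it The limit.}
The surfaces $S_k$ converge to $M$ smoothly on compact sets, and $m(S_k\cap\{|\tau|\ge R\})\le Ce^{-3R/2}$. Hence $\Gamma_k$ converges, as varifolds and in Hausdorff distance, to the closure $\Gamma_\infty$ of $\varpi^{-1}(M)$. This hypersurface is smooth away from the poles. By (M2), its tangent cone at each pole is the cone over the Clifford torus. This proves (iv).

If $\mk g\ge1$, then \eqref{vol} and Proposition \ref{plateau}(i) give $\mc H^3(\Gamma_\infty)<2\pi^2+\pi^3$. If $\mk g=0$, then $\mc H^3(\Gamma_\infty)=\pi^3$. So (iii) holds for all large $k$.

If infinitely many $\Gamma_k$ were congruent to one another, the compactness of $O(5)$ would make $\Gamma_\infty$ congruent to them, and hence smooth. So each congruence class contains only finitely many $\Gamma_k$, and a subsequence is pairwise non-congruent. Finally, by Sharp's theorem \cite{Sh}, a sequence of closed connected embedded minimal hypersurfaces in $\mb S^4$ with bounded volume and bounded index subconverges, as varifolds, to a multiple of a smooth one. Since $\Gamma_\infty$ is singular, the indices of the $\Gamma_k$ tend to infinity. This proves (ii). \qed

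\begin{thebibliography}{99}

\bibitem{Ale} H. Alencar, \emph{Minimal hypersurfaces of $\mb R^{2m}$ invariant by $SO(m)\times SO(m)$}, Trans. Amer. Math. Soc. \textbf{337} (1993), 129--141.

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem{Car} A. Carlotto, \emph{Minimal hyperspheres of arbitrarily large Morse index}, arXiv:1504.02066.

\bibitem{CS} A. Carlotto and M. B. Schulz, \emph{Minimal hypertori in the four-dimensional sphere}, Ars Inven. Anal. (2023), Paper No. 8.

\bibitem{ChS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. \textbf{81} (1985), 387--394.

\bibitem{CH} J. S. Crisp and J. A. Hillman, \emph{Embedding Seifert fibred $3$-manifolds and $\mathrm{Sol}^3$-manifolds in $4$-space}, Proc. London Math. Soc. \textbf{76} (1998), 685--710.

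\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FT} B. Firester and R. Tsiamis, \emph{Topology of minimal surfaces in the sphere from capillarity}, arXiv:2604.04928.

\bibitem{Han} W. Hantzsche, \emph{Einlagerung von Mannigfaltigkeiten in euklidische R\"aume}, Math. Z. \textbf{43} (1938), 38--58.

\bibitem{Hs83} W.-Y. Hsiang, \emph{Minimal cones and the spherical Bernstein problem, I}, Ann. of Math. \textbf{118} (1983), 61--73.

\bibitem{Hs87} W.-Y. Hsiang, \emph{On the construction of infinitely many congruence classes of imbedded closed minimal hypersurfaces in $S^n(1)$ $(n\ge3)$, I}, Duke Math. J. \textbf{55} (1987), 361--367.

\bibitem{HL} W.-Y. Hsiang and H. B. Lawson, \emph{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. \textbf{5} (1971), 1--38.

\bibitem{KW} N. Kapouleas and D. Wiygul, \emph{The index and nullity of the Lawson surfaces $\xi_{g,1}$}, Camb. J. Math. \textbf{8} (2020), 363--405.

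\bibitem{KZ} N. Kapouleas and J. Zou, \emph{Minimal hypersurfaces in $\mb S^4(1)$ by doubling the equatorial $\mb S^3$}, preprint, 2024.

\bibitem{Ko} D. Ko, \emph{Regularity of cohomogeneity two equivariant isotopy minimization problems and minimal hypersurfaces with large first Betti number on spheres}, arXiv:2512.12322.

\bibitem{LW} J. Lai and G. Wei, \emph{Minimal hypersurfaces in spheres generated by isoparametric foliations}, arXiv:2603.03676.

\bibitem{Law} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970), 335--374.

\bibitem{LM} R. B. Lockhart and R. C. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{12} (1985), 409--447.

\bibitem{Sh} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. \textbf{106} (2017), 317--339.

\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

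\bibitem{W} T. Wang, \emph{Embedded minimal $S^1$-bundles in $\mb S^4$}, arXiv:2606.31091.

\bibitem{WWZ} T. Wang, Z. Wang and X. Zhou, \emph{Equivariant min-max theory and the spherical Bernstein problem in $\mb S^4$}, arXiv:2602.03984.

\end{thebibliography}
\end{document}
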